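# No Approximation Scheme for Equilibria in Undirected Shapley Network Design Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a constant $\varepsilon>0$ such that computing a $(1+\varepsilon)$-approximate pure Nash equilibrium of an undirected Shapley network design game is hard for the class UEOPL. This holds even for broadcast games, whose price of stability is constant, and with no requirement on the cost of the equilibrium. In particular, a polynomial-time approximation scheme for equilibria would solve simple stochastic games in polynomial time. To our knowledge, earlier hardness results for finding an equilibrium of these games concern only exact equilibria. Our proof uses probabilistically checkable proofs to let players with small costs control players with exponentially larger costs.

## 1 Introduction

When the users of a network pay for it themselves, a planner cannot impose a design. She can only suggest one from which nobody wants to depart. Anshelevich et al. [4] studied this situation in the Shapley network design game. Each of $k$ players chooses a path between her terminals, and the cost of an edge is split evenly among its users. The *price of stability* compares the cheapest Nash equilibrium with the cheapest network. It is at most the harmonic number $H_k$, which is tight in directed graphs [4].

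Undirected graphs behave better. Disser, Feldmann, Klimm and Mihalák [14] gave the first bound below $H_k$ for all $k$, and Mamageishvili, Mihalák and Montemezzani [18] improved it to about $H_{k/2}$. Recently, Mamageishvili [17] proved $O((\log\log k)^2)$ in general and $O(\log\log k)$ when all players have the same target. For broadcast games, in which moreover every other vertex is a source, the price of stability is constant [11].

These theorems say that the planner has a good suggestion, but not how she can find it. The bounds in [14, 17, 18] are proved for a global minimum of Rosenthal's potential [22]. Finding even a local minimum, that is, an exact equilibrium, is PLS-complete in directed graphs (Syrgkanis [26]) and in undirected graphs (Bilò, Flammini, Monaco and Moscardelli [10]). Such results leave room for an approximation scheme, which would suffice whenever players ignore small relative savings.

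For general congestion games, Skopalik and Vöcking [25] proved that approximate equilibria are PLS-hard to find. Their proof relies on very steep cost functions, whereas one additional user changes a Shapley cost share by a factor of at most two. For linear latencies, Caragiannis et al. [13] compute constant-factor approximate equilibria in polynomial time. Mixed equilibria of linear network congestion games were recently shown to be CLS-complete [3].

### Our Contribution

We show that there is a constant $\varepsilon>0$ for which finding a $(1+\varepsilon)$-approximate equilibrium of an undirected broadcast game is UEOPL-hard (Theorem 7). The class UEOPL of Fearnley et al. [15] contains simple stochastic games and the P-matrix linear complementarity problem, and it is hard under cryptographic assumptions [12]. So, unless this class is easy, no bound on the price of stability can be turned into an approximation scheme, even in the most restricted of the standard settings.

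The main difficulty is the following. Hard instances need costs on many scales. A player with large costs easily dictates the choice of a player with small costs, so circuits can be evaluated from large scales to small ones. The result must then be carried back up. If every decision has a constant relative margin, the scale can grow only by a constant factor per step. A wrong value at a large scale may then hold itself in place against the correct signal from below.

We therefore transmit data as a probabilistically checkable proof in which no set of wrong bits can sustain itself (Section 4). A stack of copies of this proof, each on twice the scale of the previous one, carries a witness upwards without any error (Section 5). Section 3 shows how players can simulate such a system, and why they cannot escape it by sharing unintended edges.

The proof system is assembled from known techniques: arithmetization [7], aggregation along curves and composition [5], low-degree tests [1, 6], and an inner code of constant degree in the spirit of [2]. The contraction argument resembles the analysis of expander codes [24], and the use of expanders to reduce degrees goes back to [19]. Rubinstein [23] used probabilistically checkable proofs to show hardness of approximate mixed equilibria in bimatrix games.

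## 2 Problem Definition and Preliminaries

A game is given by an undirected graph with edge costs $c_e>0$ and a source-target pair for each player. A strategy is a simple path between the player's terminals. A player pays $c_e/k_e$ for each edge $e$ of her path, where $k_e$ is the number of users of $e$. A profile is a *$(1+\varepsilon)$-equilibrium* if each player's cost is at most $1+\varepsilon$ times her cost after any unilateral deviation. In a *broadcast game*, all players have the same target $t$, and every other vertex is the source of exactly one player.

We reduce from the following problem, which is complete for UEOPL and is called UniqueForwardEOPL+1 in [15].

**Unique Line.** We are given circuits $S:\{0,1\}^\nu\to\{0,1\}^\nu$ and $V:\{0,1\}^\nu\to\{0,\dots,2^m-1\}$. Call $z$ a *point of the line* if $S(z)\ne z$. The string $0^\nu$ is a point of the line, and $V(0^\nu)=0$. We must find one of the following:

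1. a point $z$ of the line such that $S(z)$ is not a point of the line or $V(S(z))\ne V(z)+1$;
2. two distinct points of the line with the same value of $V$.

For a vector $x$, we write $\|x\|$ for the *mean* of the absolute values of its entries, and we measure distances in this norm. Degrees of polynomials are total degrees unless stated otherwise. We use three known facts.

**Fact A** (see [16]). For every $\lambda>0$ there is a $d$ such that, for every $N$, one can construct in time polynomial in $N$ a $d$-regular bipartite multigraph with $N$ vertices per side and normalized second singular value at most $\lambda$.

**Fact B** [6, 20]. There is a constant $c_0$ such that for every $\delta\in(0,1/2)$ there is a $\delta'>0$ with the following property. Let $|\mathbb F|\ge(pD/\delta)^{c_0}$ and $f:\mathbb F^p\to\mathbb F$. Suppose that, on average over all lines, $f$ agrees on a $\delta$ fraction of the line with some univariate polynomial of degree at most $D$. Then $f$ agrees with a polynomial of degree at most $D$ on a $\delta'$ fraction of $\mathbb F^p$. If $\delta'>2\sqrt{D/|\mathbb F|}$, all such polynomials can be listed in time polynomial in $|\mathbb F|^p$.

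**Fact C** [1, 8, 21]. For all $r$ and $\beta>0$ there is a $c_1>0$ with the following property. If $f:\mathbb F_2^q\to\mathbb F_2$ has distance more than $\beta$ from all polynomials of degree at most $r$, then
$$\sum_{I\subseteq\{1,\dots,r+1\}}f\Big(b_0+\sum_{i\in I}b_i\Big)\neq0$$
with probability at least $c_1$ over uniform $b_0,\dots,b_{r+1}$. A polynomial of degree at most $r$ can be recovered in time polynomial in $2^q$ from any function at distance less than $2^{-r-1}$.

## 3 Circuits Made of Players

We first pass to a simpler game. In a *facility game*, every facility $f$ has a cost $c_f>0$ and at least one *resident*, who always uses $f$. The other players are *commuters*. A commuter chooses one of two facilities and pays a nonnegative fee, which depends on her and on the facility, plus an equal share of the facility's cost.

The game is *$\Gamma$-bounded* if at most $\Gamma$ players can use any one facility, the costs of a commuter's two facilities differ by a factor of at most $\Gamma$, and all fees at $f$ are at most $\Gamma c_f$. The *size* $\sigma_i$ of player $i$ is the least cost of a facility available to her. A profile is *$\zeta$-stable* if no commuter $i$ can save more than $\zeta\sigma_i$.

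**Lemma 1.** *For all $\Gamma\ge1$ and $\zeta\in(0,1]$ there is an $\varepsilon>0$ such that every $\Gamma$-bounded facility game can be transformed in polynomial time into a broadcast game whose $(1+\varepsilon)$-equilibria correspond to $\zeta$-stable profiles.*

*Proof.* Let $B=5\Gamma^3$ and $\varepsilon=\zeta/(4B)$. Each facility $f$ becomes a vertex, joined to $t$ by an edge of cost $c_f$. One resident starts at $f$. Each further resident starts at her own leaf, joined to $f$ at cost $c_f$. Commuter $i$ starts at her own vertex, which is joined to each of her two facilities by an *access edge* of cost $B\sigma_i$ plus the fee.

Consider a $(1+\varepsilon)$-equilibrium. Player $i$ has a path of total cost at most $2B\sigma_i$. So she pays at most $4B\sigma_i$, and no deviation saves her more than $4\varepsilon B\sigma_i=\zeta\sigma_i$.

Let $f(i)$ be the first facility on her path, and call the part of the path after $f(i)$ her *tail*. She is *stray* if her tail is not the edge $\{f(i),t\}$. As she could replace her tail by this edge, she pays at most $c_{f(i)}+\zeta\sigma_i\le2\Gamma\sigma_i$ for it.

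The tail of a stray player $i$ starts with an access edge at $f(i)$. This edge costs at least $Bc_{f(i)}/\Gamma\ge B\sigma_i/\Gamma$, and it is the first edge of at most $\Gamma$ tails. Only its owner can use an access edge outside a tail. Hence, if an access edge occurs in some tail, at least half of its cost is paid in tails. Summing over the stray players gives
$$\frac{B}{2\Gamma^2}\sum_{i\text{ stray}}\sigma_i\le2\Gamma\sum_{i\text{ stray}}\sigma_i .$$
By the choice of $B$, nobody is stray. The profile is therefore a profile of the facility game. The term $B\sigma_i$ is common to both options of commuter $i$, so the profile is $\zeta$-stable. ∎

Facility games can simulate circuits that mix Boolean and analog parts. A *$(\Delta,\Lambda)$-circuit* has nodes of two kinds. Every node $v$ has a *scale* $\mu_v$, which is a power of two.

- A *gate* $g$ has a value $\xi_g\in\{0,1\}$ and at most two input nodes.
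- A *unit* $v$ has a value $\xi_v\in[0,1]$ and a *field*
$$\phi_v=h_v+\sum_{\text{units }u\ne v}J_{uv}\xi_u+\sum_{\text{gates }g}I_{gv}\xi_g .$$
The couplings are symmetric, $J_{uv}=J_{vu}$. The absolute values of the coefficients of $\phi_v$, including $h_v$, sum to at most $\mu_v$. The scales of coupled units differ by a factor of at most two.

A *wire* runs to each gate from each of its inputs, and from $g$ to $v$ whenever $I_{gv}\ne0$. Along a wire, the scale drops by a factor between $\Lambda$ and $\Lambda^2$. Every node is incident to at most $\Delta$ wires and couplings.

A state assigns a value to each node and a bit to each wire. It is *$\omega$-consistent* if the following hold:

- a wire carries the value of its start node whenever that value is $0$ or $1$;
- the value of a gate is the NOR of the bits on its incoming wires;
- $\xi_v=1$ for each unit with $\phi_v>\omega\mu_v$, and $\xi_v=0$ for each unit with $\phi_v<-\omega\mu_v$.

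**Lemma 2.** *For all $\Delta$ and $\omega>0$ there are $\Gamma$, $\zeta$ and a power of two $\Lambda$ such that every $(\Delta,\Lambda)$-circuit can be transformed in polynomial time into a $\Gamma$-bounded facility game whose $\zeta$-stable profiles yield $\omega$-consistent states.*

*Proof.* We choose an integer $L$ large in terms of $\Delta$ and $\omega$, then $\Lambda$ large in terms of $L$, and finally $\zeta$ small. Put $M=4L^4$ and $\kappa_v=\mu_v/L$.

A gate $g$ becomes a facility with cost $\mu_g$ and one resident. A unit $v$ becomes two facilities $v^+$ and $v^-$, each with cost $\kappa_vM^2$ and $M$ residents. A *pool* of $L^2$ commuters chooses between $v^+$ and $v^-$, and $\xi_v$ is the fraction of the pool at $v^+$.

Each wire or coupling will add at most $9L$ commuters, so at most $2L^2$ commuters can use $v^\pm$. If $n_f$ commuters are at $f=v^\pm$, we call $d_f=\kappa_vn_f$ the *discount* of $f$. We have
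$$\frac{M^2}{M+n}=M-n+\frac{n^2}{M+n}.$$
Thus the share of a commuter who is at $f$, or who moves to $f$, is within $\kappa_v$ of $\kappa_vM-d_f$. Moreover,
$$0\le d_f-L\mu_vy_f\le9\Delta\mu_v,\qquad\text{where } y_{v^+}=\xi_v,\quad y_{v^-}=1-\xi_v. \tag{1}$$

*Wires leaving a gate.* A wire from $g$ to a gate gets one commuter between the two facilities. A wire from $g$ to a unit $v$ gets $\lfloor|I_{gv}|/\kappa_v\rfloor\le L$ commuters between $g$ and $v^+$ if $I_{gv}>0$, and between $g$ and $v^-$ otherwise. We call all these commuters the *readers* of $g$ and number them from $1$. There are at most $\Delta L$ of them.

Reader $i$ has fee $0$ at $g$ and fee $\frac{\mu_g}{2}\big(\frac1{i+1}+\frac1{i+2}\big)$ at her other facility. For large $\Lambda$, the cost of that facility is negligible compared with $\mu_g/(\Delta L+2)^2$. So in a $\zeta$-stable profile she is at $g$ exactly if at least $i$ other commuters are there.

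Suppose no commuter of an incoming wire is at $g$. Then no reader is at $g$, since the one with the highest number would leave. Suppose some commuter of an incoming wire is at $g$. Then all readers are at $g$, since the absent one with the lowest number would join. Let a wire carry the bit $1$ if its commuters are at its end node. Then every gate computes NOR and passes on its value.

*Wires leaving a unit.* A wire from $v$ to $g$ gets one commuter, with fee $0$ at $v^-$ and fee $\kappa_vM-L\mu_v/2$ at $g$. By (1), she is at $g$ if $\xi_v=1$ and at $v^-$ if $\xi_v=0$.

*Couplings.* Consider a commuter between facilities $f$ and $f'$ of units $v$ and $u$, where possibly $u=v$. By choosing her fees we can give her any *threshold* $\tau$, in the following sense. She is at $f$ if $d_f-d_{f'}>\tau+2(\kappa_u+\kappa_v)$, and at $f'$ if $d_f-d_{f'}<\tau-2(\kappa_u+\kappa_v)$.

For a coupling $J=J_{uv}$, take $(f,f')=(v^+,u^+)$ if $J<0$ and $(f,f')=(v^-,u^+)$ if $J>0$. Let $\gamma=\mu_u\mu_v/|J|\ge\max(\mu_u,\mu_v)$. For each multiple of $\gamma$ of absolute value at most $2L(\mu_u+\mu_v)$, add one commuter with that threshold. These are at most $9L$ commuters.

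The number of them at $f$ is $(d_f-d_{f'})/\gamma+\text{const}+O(1)$, where "const" denotes a computable quantity independent of the profile. By (1), their contribution to $d_f$ is
$$|J|\Big(\frac{\mu_v}{\mu_u}y_f-y_{f'}\Big)+\text{const}+O(\Delta\mu_v/L).$$
For either sign of $J$, their contribution to $d_{v^+}-d_{v^-}$ is therefore
$$|J|\frac{\mu_v}{\mu_u}\xi_v+J\xi_u+\text{const}+O(\Delta\mu_v/L).$$
The same holds with $u$ and $v$ exchanged. Adding up the pool, the wires and the couplings of $v$, we obtain
$$d_{v^+}-d_{v^-}=\alpha_v\xi_v+\beta_v+\phi_v+O(\Delta^2\mu_v/L). \tag{2}$$
Here $\beta_v$ is independent of the profile, and $\alpha_v=2L\mu_v+\sum_u|J_{uv}|\mu_v/\mu_u\le3L\mu_v$.

*Pools.* Give the $i$-th member of the pool of $v$ the threshold $\alpha_vi/L^2+\beta_v$ for choosing $v^+$. If $\xi_v<1$, some member with $i\le L^2\xi_v+1$ is at $v^-$, and (2) gives $\phi_v\le O(\Delta^2\mu_v/L)$. If $\xi_v>0$, some member with $i\ge L^2\xi_v$ is at $v^+$, and (2) gives $\phi_v\ge-O(\Delta^2\mu_v/L)$. For large $L$, the state is thus $\omega$-consistent.

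All numbers of users, all cost ratios, and all fees relative to costs are bounded in terms of $\Delta$, $L$ and $\Lambda$. This determines $\Gamma$. ∎

A chain with an even number of negations can copy a bit across any drop in scale that is a power of two and at least $\Lambda^3$. Consequently, a Boolean circuit of depth $p$ with fan-in and fan-out two can be placed between prescribed input and output scales, provided that every input scale is at least $\Lambda^{O(p)}$ times every output scale. The number of added gates is polynomial in the size of the circuit and the logarithm of the largest drop.

## 4 Rigid Proofs

Let $C$ be a NAND circuit with $n$ nodes, of which the first $\nu$ are the inputs and the last is the output. A *witness* is an input $y$ with $C(y)=1$. We construct a proof system whose queries depend only on $n$ and $\nu$. The circuit affects only which answers are accepted. Throughout, $n$ is sufficiently large and $o(1)$ refers to $n\to\infty$.

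**The outer proof.** Let $h=\lceil\log n\rceil$, and let $j$ be minimal with $h^j\ge n$. Let $\mathbb F$ be a field of characteristic two and size $\Theta(\log^{c_2}n)$, for a sufficiently large absolute constant $c_2$. Fix $H\subseteq\mathbb F$ with $|H|=h$. Pad $C$ to $h^j$ nodes and identify them with $H^j$.

The *extension* of a function on a power of $H$ is the polynomial of degree less than $h$ in each variable that agrees with it. Let $G_1,G_2,G_3$ be the extensions of the indicator functions of three disjoint subsets of $H^{3j}$:

- the triples $(a,b,c)$ such that node $c$ is the NAND of $a$ and $b$;
- the triples $(a,a,a)$ such that $a$ is an input;
- the triple $(a,a,a)$ such that $a$ is the output.

For a witness $y$, let $f$ be the extension of the node values. For $x=(a,b,c)\in\mathbb F^{3j}$ define
$$Q_{-1}(x)=f(a),\qquad Q_0(x)=G_1(x)\big(f(a)f(b)+f(c)-1\big)+G_2(x)\big(f(a)^2-f(a)\big)+G_3(x)\big(f(a)-1\big).$$
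For $1\le i\le3j$, obtain $Q_i$ from $Q_{i-1}$ by Lagrange interpolation in the $i$-th variable from its values on $H$. Then $Q_{3j}$ is the extension of $Q_0|_{H^{3j}}$, so it is zero. Finally, fix distinct elements $\iota_{-1},\dots,\iota_{3j}\in\mathbb F$. Let $P_y(w,x)$ be the polynomial of degree at most $3j+1$ in $w$ with $P_y(\iota_i,x)=Q_i(x)$. It has $p=3j+1$ variables and degree at most $D=O(jh)$.

Given a polynomial $P$ of degree at most $D$, the *outer verifier* puts $Q_i(x)=P(\iota_i,x)$ and $f(a)=Q_{-1}(a,0,0)$. At a random point $z=(w,x)$ it checks the following identities:

- $P$ equals its interpolation in $w$ from the values at the $\iota_i$;
- $f$ equals its interpolation from $H$ in each variable;
- all $Q_i$ satisfy the definitions above, and $Q_{3j}=0$.

This takes $t=O(j^2h)$ queries. If all identities hold as polynomials, then $Q_0$ vanishes on $H^{3j}$, and $P=P_y$ for a witness $y$. Otherwise one of them, of degree $O(D)$, is false, and the verifier accepts with probability $o(1)$.

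Let $\gamma_z$ be the curve of degree less than $t$ that passes through these queries at $t$ fixed parameters $s_1,\dots,s_t$. A *surface* is a triple $\tau=(z,v,v')\in(\mathbb F^p)^3$, with the map
$$\psi_\tau(s,u,u')=\gamma_z(s)+uv+u'v'.$$
Since $p\log|\mathbb F|=O(\log n)$, there are polynomially many surfaces.

A *label* of $\tau$ is a polynomial $\ell(s,u,u')$ of degree at most $Dt$ in $s$ and at most $D$ in $(u,u')$, such that the outer verifier at $z$ accepts the answers $\ell(s_i,0,0)$. Once a witness $y$ is fixed, $P_y\circ\psi_\tau$ is the *true* label and all others are *false*.

Let $A=\mathbb F\times\mathbb F\times(\mathbb F\setminus\{0\})$. Distinct polynomials with the degree bounds of a label agree on an $o(1)$ fraction of $A$. For each $a\in A$, the point $\psi_\tau(a)$ is uniform if $\tau$ is. A random *link* consists of a uniform point $x\in\mathbb F^p$ and two independent uniform pairs $(\tau,a)$, $(\tau',a')$ with $\psi_\tau(a)=\psi_{\tau'}(a')=x$. Labels of $\tau$ and $\tau'$ *agree* on the link if $\ell_\tau(a)=\ell_{\tau'}(a')$.

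**Lemma 3.** *Fix $\rho\in(0,1)$. Let $y$ be a witness, and let $B$ be a set consisting of a $b$ fraction of the surfaces, each with a false label. If*
$$\Pr[\tau,\tau'\in B\text{ and their labels agree}]>\rho b,$$
*then a witness $y'\ne y$ can be found in polynomial time.*

*Proof.* For two random elements of $A$, the pairs $(u,u')$ are linearly independent with probability $1-1/|\mathbb F|$. In that case, their images under a random surface are independent. Hence the operator that averages a function over a surface has squared norm at most $1/|\mathbb F|$ on functions of mean zero. Applying its adjoint to the indicator of $B$ gives
$$\Pr[\tau,\tau'\in B]\le b^2+b/|\mathbb F|.$$
So $b\ge\rho/2$, and the probability in the lemma is at least $2\delta$, where $\delta=\rho^2/4$.

Let $p_x(\alpha)=\Pr[\tau\in B,\ \ell_\tau(a)=\alpha\mid x]$. Then $\mathbb E_x\sum_\alpha p_x(\alpha)^2\ge2\delta$. Call $\alpha$ *popular* at $x$ if $p_x(\alpha)\ge\delta$. The other values contribute at most $\delta$ to this expectation. For $i\le1/\delta$, let $f_i(x)$ be the $i$-th popular value at $x$, or $x_1^{D+1}$ if there is none. For some $i$ we have
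$$\Pr_{\tau,a}[\tau\in B,\ \ell_\tau(a)=f_i(\psi_\tau(a))]\ge\delta^2 .$$

For fixed $s$ and $u'\ne0$, the map $u\mapsto\psi_\tau(s,u,u')$ is a uniformly random line, apart from the rare case $v=0$. On this line the label has degree at most $D$. By Fact B, we can list a polynomial $P$ of degree at most $D$ that agrees with $f_i$ on a constant fraction $\delta'$ of the points.

The polynomial $P$ agrees with $x_1^{D+1}$ on only an $o(1)$ fraction, so $P(x)$ is popular for at least a $\delta'/2$ fraction of the points $x$. It follows that at least a $\delta\delta'/2-o(1)$ fraction of all surfaces lie in $B$ and satisfy $\ell_\tau=P\circ\psi_\tau$. The outer verifier thus accepts $P$ with constant probability, and $P=P_{y'}$ for a witness $y'$. Since these labels are false, $y'\ne y$. We find $y'$ by trying all $i$ and all listed polynomials. ∎

**The inner proof.** The *bits* of a label $\ell$ are the values $\lambda(\ell(a))$, for all $a\in\mathbb F^3$ and all $\mathbb F_2$-linear maps $\lambda:\mathbb F\to\mathbb F_2$.

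**Lemma 4.** *There is an absolute constant $r$ with the following property. The labels $\ell$ of a surface can be encoded by polynomials $\Pi_\ell$ over $\mathbb F_2$ of degree at most $r$ in $O(\log n)$ variables, so that each bit of $\ell$ is the value of $\Pi_\ell$ at a fixed point. An inner verifier with $O(\log n)$ random bits and $O(1)$ queries accepts every $\Pi_\ell$, and rejects every other polynomial of degree at most $r$ with probability at least $2^{-3r}$. Its queries do not depend on $C$.*

*Proof.* Once the values of $G_1,G_2,G_3$ at $z$ are fixed, a Boolean circuit of polylogarithmic size decides whether a string lists the bits of a label. Let $q=\lfloor\sqrt{\log n}\rfloor$, and let $c$ be an absolute constant such that $q^c$ exceeds the size of this circuit. Pad its vector of node values with zeros. Labels then correspond bijectively to the solutions $w\in\mathbb F_2^{q^c}$ of a system
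$$\sum_{i,i'}A_{eii'}w_iw_{i'}=b_e,\qquad e,i,i'\in\{1,\dots,q\}^c .$$
Regard $w$, $b$ and $A$ as the coefficients of multilinear forms $W$, $\hat b$ and $\hat A$ with $c$, $c$ and $3c$ arguments from $\mathbb F_2^q$. There is a unique multilinear form $T$ in $c$ vectors $\mathbf e$ and $2c$ matrices from $\mathbb F_2^{q\times q}$ with
$$T(\mathbf e,u_1v_1^{\top},\dots,u_{2c}v_{2c}^{\top})=\hat A(\mathbf e,u_1,\dots,u_{2c})\,W(v_1,\dots,v_c)\,W(v_{c+1},\dots,v_{2c}). \tag{3}$$
Expanding the identity matrix $I$ shows that $w$ solves the system exactly if
$$T(\mathbf e,I,\dots,I)=\hat b(\mathbf e)\quad\text{for all }\mathbf e. \tag{4}$$
Let $\Pi_\ell(X,Y)=W(X)+T(Y)$ and $r=3c$. The entries of $w$ are values of $W$ at tuples of unit vectors.

Given $\Pi$, the verifier puts $W(X)=\Pi(X,0)$ and $T(Y)=\Pi(0,Y)$. At random arguments, it checks that $\Pi=W+T$, that $W$ and $T$ are additive in each argument, and that (3) and (4) hold. If all these identities hold everywhere, then $\Pi$ encodes a label. Each has degree at most $3r$, so a false one fails with probability at least $2^{-3r}$. ∎

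We now combine the two levels. Part (c) of the next lemma is the property that prevents wrong bits from supporting each other.

**Lemma 5.** *There is a constant $\theta\in(0,1)$ such that for every $\eta>0$ there is an $s$ with the following property. From $n$ and $\nu$ one can compute in polynomial time a set of positions and a list of tests. Each test has $s$ slots, each slot points to a position, and every position occupies the same number of slots. From $C$ one can compute in polynomial time a set of legal views in $\{0,1\}^s$ for each test, and for each witness $y$ an assignment $\pi(y)$ of bits to the positions, such that:*

*(a) The restriction of $\pi(y)$ to any test is legal. We call it the true view, and all other legal views false. The bits of $y$ appear in $\pi(y)$ at positions that do not depend on $C$.*

*(b) Distinct legal views of a test have distance at least $\theta$.*

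*(c) Let $x$ assign a number in $[0,1]$ to each position. Then at most an $\eta\|x-\pi(y)\|$ fraction of the tests have a false view within distance $\theta$ of the restriction of $x$, or else a witness $y'\ne y$ can be found in polynomial time.*

*Proof.* Each surface gets a *table*, with one position for every point in the domain of the polynomials $\Pi_\ell$. In $\pi(y)$, the table holds the encoding of the true label. Put $\beta=2^{-r-4}$, take $c_1$ from Fact C, and choose a rational $\theta>0$ with $4\theta\le\min(\beta,c_1/2^{r+2})$.

Let $R$ be a large constant depending on $\eta$. A test chooses a link, $R$ independent runs of the inner verifier for each of its two tables, and $R$ random linear maps $\lambda_i:\mathbb F\to\mathbb F_2$. In the table of $\tau$, let $p_1,p_2,\dots$ be the queries of these runs together with the points that hold the bits $\lambda_i(\ell_\tau(a))$. The test also chooses uniform vectors $v_1,\dots,v_R$. Its first half has a slot for each pair $(\mathbf a,\mathbf b)$ of binary vectors with $\mathbf b\ne0$, which points to
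$$\sum_i\mathbf a_ip_i+\sum_i\mathbf b_iv_i .$$
Its second half is defined in the same way for $\tau'$, with fresh vectors. We list the tests for all random choices. There are polynomially many, and every slot is uniformly distributed over the positions.

A view is legal if it meets two conditions. First, each half is given by a polynomial of degree at most $r$ in $(\mathbf a,\mathbf b)$. Setting $\mathbf b=0$, this polynomial assigns values to the points $p_i$. Second, these values pass all runs of the inner verifier, and the two halves give the same values to the $R$ label bits.

Part (a) follows, because the bits of $y$ are values of $P_y$ at fixed points. For $R>r$, distinct polynomials differ on at least a $2^{-r-1}$ fraction of a half. This gives (b).

For (c), round $x$ to a Boolean vector $\tilde x$. This at most doubles the distance to any Boolean vector. Say that a legal view *fits* if it has distance at most $4\theta$ from $\tilde x$ on each half. Every legal view within distance $\theta$ of $x$ fits. We need two estimates, with the link and the points $p_i$ fixed. The implied constants depend only on $r$.

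(i) *Suppose the table of $\tau$ in $\tilde x$ has distance $\beta_\tau\le\beta$ from a polynomial $\Pi$ of degree at most $r$. Then the probability that some fitting view differs from $\Pi$ on the first half is $O(2^{-R}\beta_\tau)$.*

Indeed, in this event $\tilde x$ differs from $\Pi$ on at least a $2^{-r-1}-4\theta\ge2^{-r-2}$ fraction of that half. Slots with different $\mathbf b$ are independent and uniform. So this fraction has mean $\beta_\tau$ and variance $O(2^{-R}\beta_\tau)$, and Chebyshev's inequality applies.

(ii) *Suppose the table has distance more than $\beta$ from all such polynomials. Then some view fits with probability $O(2^{-R})$.*

Consider the tuples $(b_0,\dots,b_{r+1})$ of slots whose $\mathbf b$-parts are linearly independent. Each points to a uniform tuple in the table, and all but an $O(2^{-R})$ fraction of pairs of tuples are independent. The fraction of tuples for which the sum in Fact C is nonzero therefore has mean at least $c_1$ and variance $O(2^{-R})$. If a view fits, this fraction is at most $2^{r+1}\cdot4\theta\le c_1/2$. Chebyshev's inequality gives the claim.

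Give $\tau$ the label $\ell$ if its table in $\tilde x$ is within distance $\beta$ of $\Pi_\ell$. This label is unique if it exists, and it can be computed by Fact C. Consider a link on which some surface has no label, or on which the two labels disagree. By (i), (ii) and Lemma 4, the probability that some view fits is at most
$$\eta_R=O(2^{-R})+(1-2^{-3r})^R .$$

We now bound the probability that a fitting view differs from the true view on the first half. Let $b\le\|\tilde x-\pi(y)\|/\beta$ be the fraction of surfaces that do not have their true label. There are four contributions.

- Links on which $\tau$ has its true label contribute $O(2^{-R})\|\tilde x-\pi(y)\|$, by (i).
- Among the remaining links, those with a missing label or a disagreement contribute at most $\eta_Rb$.
- Links on which a false label of $\tau$ agrees with the true label of $\tau'$ contribute $o(1)\,b$. On such a link, the false and the true label of $\tau$ agree at $a$.
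- Links on which two false labels agree contribute at most $\rho b$, unless Lemma 3 yields a second witness.

The second half is symmetric, and $\|\tilde x-\pi(y)\|\le2\|x-\pi(y)\|$. Since $\beta$ is an absolute constant, taking $R$ large and $\rho$ small proves (c). ∎

## 5 Hardness of Broadcast Games

Apply Lemma 5 with $\eta=\theta/128$, and Fact A with $\lambda^2\le\theta^3/512$. Give each position as many *copies* as it occupies slots. Join its slots to its copies by the $d$-regular graph of Fact A.

An *amplifier* consists of layers $0,1,2,\dots$ of units. Layer $i$ has *weight* $w=2^i$, and its units have scale $2^{s+3}w$. It contains a unit for every copy, and a unit called a *latch* for every test and every $a\in\{0,1\}^s$. The fields are as follows.

- For each expander edge between slot $j$ of a test and a copy, the latch $a$ of that test is coupled to this copy in its own layer with strength $(2a_j-1)w/d$. It is coupled to the same copy in the next layer, if there is one, with strength $\frac\theta8(2a_j-1)w/d$. Parallel couplings are added.
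- The latch has the constant term $w(s\theta/4-\sum_ja_j)$. It also receives a *flag* bit from a gate, with coefficient $-sw$.
- A copy in layer $0$ receives an *offer* bit $o$ from a gate, through the term $\frac\theta{16}(2o-1)$.

The coefficients of each field sum in absolute value to at most the scale of the unit. Degrees are bounded by a constant $\Delta$, which we take to be at least $4$. Put $\omega=\theta/2^{s+9}$, so that $\omega$ times the scale of a unit is $\theta w/64$.

**Lemma 6.** *Consider an $\omega$-consistent state in which the flags mark exactly the views that are illegal for $C$, and the offers are the bits of $\pi(y)$ for a witness $y$. Then all copies in all layers hold the bits of $\pi(y)$, or a witness $y'\ne y$ can be found in polynomial time.*

*Proof.* In a layer of weight $w$, let $\bar x$ assign to each slot the average value of its $d$ adjacent copies. The field of a latch $a$ equals
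$$sw\Big(\frac\theta4-\|\bar x-a\|-\text{flag}\Big)$$
up to a term of absolute value at most $\theta sw/8$, which comes from the next layer. Here the norm is taken over the slots of its test. Call a latch *active* if its value is positive. An active latch is legal and has $\|\bar x-a\|<\theta/2$. By Lemma 5(b), each test has at most one active latch. A legal latch with $\bar x=a$ has value $1$.

Assume that Lemma 5(c) yields no second witness in any layer. We show by induction that in each layer all copies are correct, all true latches have value $1$, and all other latches have value $0$.

Consider a layer of weight $w$. By the offers or by the induction hypothesis, each copy receives from below a field of $\theta w/16$ in the direction of its correct bit. An edge to a test with an active false latch contributes at most $w/d$ in the opposite direction. Its other edges contribute nothing in that direction. So a copy that is not exactly correct has at least a $\theta/32$ fraction of its edges leading to such tests.

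Let $F$ be the fraction of tests with an active false latch. Let $E$ be the mean absolute difference between the copies and their correct bits. By regularity,
$$E\le32F/\theta. \tag{5}$$

Let $x$ assign to each position the average of all its copies, so that $\|x-\pi(y)\|=E$. A test with an active false latch is of one of two kinds.

- The view of that latch is within distance $\theta$ of $x$. By Lemma 5(c), this holds for at most an $\eta E$ fraction of the tests.
- We have $\|\bar x-x\|\ge\theta/2$ on the slots of the test. By expansion, the mean of $(\bar x-x)^2$ over all slots is at most $\lambda^2$ times the average variance among the copies of a position, which is at most $\lambda^2E$. So this holds for at most a $4\lambda^2E/\theta^2$ fraction of the tests.

Together, $F\le\theta E/64$. With (5) we get $E\le E/2$, and hence $E=0$. All copies are correct, and the claim about the latches follows from the first paragraph. ∎

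The lemmas combine to give our main result.

**Theorem 7.** *There is a constant $\varepsilon>0$ such that computing a $(1+\varepsilon)$-equilibrium of an undirected broadcast game with Shapley cost sharing is UEOPL-hard under polynomial-time reductions.*

*Proof.* The constants $\Delta$ and $\omega$ above determine $\Lambda$, $\Gamma$ and $\zeta$ by Lemma 2, and then $\varepsilon$ by Lemma 1. It suffices to reduce Unique Line to finding an $\omega$-consistent state of a $(\Delta,\Lambda)$-circuit.

For $1\le j\le m$ and $z\in\{0,1\}^\nu$, let $C_{j,z}$ be a circuit that accepts $y$ exactly if $y$ is a point of the line and $V(y)=V(z)+2^{m-j}$. Pad all these circuits to a common polynomial size. We use $m$ amplifiers. Let $y_j$ be the string read by wires from the top layer of amplifier $j$, at copies of the positions specified in Lemma 5(a). Gates compute the following.

1. The strings $z_0=0^\nu$ and $z_1,\dots,z_m$. Here $z_j=y_j$ if $C_{j,z_{j-1}}$ accepts $y_j$, and $z_j=z_{j-1}$ otherwise.
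2. The flags of amplifier $j$ for the circuit $C_{j,z_{j-1}}$.
3. The offers of amplifier $j$. They are the bits of $\pi(S(z_m))$ for $C_{j,z_{j-1}}$ if $S(z_m)$ is a witness, and zeros otherwise.

Let $K$ be a power of two. Place the bits of $z_j$ at scale $K^{2(m-j)+1}$, and give amplifier $j$ as many layers as it needs to reach scale $K^{2(m-j)+2}$. In each of the three computations, every input scale then exceeds every output scale by a factor $\Omega(K)$.

The number of layers is $O(m\log K)$. The depth of each computation, including the fan-out to all layers, is a fixed polynomial plus the logarithm of this number. By the remark after Lemma 2, the gates can be placed as required if $\log K$ is a sufficiently large polynomial. The resulting circuit has polynomial size, and its numbers have polynomially many bits.

Consider an $\omega$-consistent state. Wires always carry bits, so all $y_j$ and $z_j$ are well-defined strings, and the three computations are correct. Let $b_j=1$ if $C_{j,z_{j-1}}$ accepts $y_j$, and $b_j=0$ otherwise. Every $z_j$ is a point of the line, and
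$$V(z_j)=\sum_{i\le j}b_i2^{m-i}.$$

If $z_m$ is a solution of the first kind, we are done. Otherwise $y=S(z_m)$ is a point of the line with $V(y)=V(z_m)+1<2^m$. So some $b_j$ is zero, and we take the largest such $j$. Then $V(y)=V(z_{j-1})+2^{m-j}$, which means that $y$ is a witness for $C_{j,z_{j-1}}$.

Lemma 6 applies to amplifier $j$. Its first outcome would give $y_j=y$, contradicting $b_j=0$. Hence we find a witness $y'\ne y$. The strings $y$ and $y'$ are distinct points of the line with the same value of $V$, and so they form a solution of the second kind. ∎

By the containments proved in [15], we obtain the following corollary.

**Corollary 8.** *Suppose that, for every fixed $\varepsilon>0$, a $(1+\varepsilon)$-equilibrium of an undirected Shapley network design game can be computed in polynomial time, even just for broadcast games. Then every problem in UEOPL can be solved in polynomial time, including simple stochastic games and the P-matrix linear complementarity problem.*

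## 6 Conclusions

Undirected networks have much cheaper equilibria than the $H_k$-bound suggests. We showed that, unless UEOPL is easy, even an approximate equilibrium of arbitrary cost cannot be found efficiently, and that this is already so for broadcast games.

Our result concerns computation and does not change the bounds on the price of stability, where the lower bound of [9] and the upper bound of [17] remain apart. Our constant $\varepsilon$ is very small, and we made no attempt to optimize it. It would be interesting to determine the best factor achievable in polynomial time. We also do not prove PLS-completeness. If a circuit has two witnesses, the other one can occupy an amplifier and block the offer, which is why we reduce from a problem in which a second witness is itself a solution.
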